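# Mating Siegel quadratic polynomials with the limbs of the Mandelbrot set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_\theta(z)=e^{2\pi i\theta}z+z^2$, where $\theta$ is of bounded type. We prove that $f_\theta$ is conformally mateable with every quadratic polynomial that has a connected, locally connected Julia set and no irrationally indifferent fixed point. The second polynomial may be critically recurrent or infinitely renormalizable, and it may have Siegel disks of higher period.

The main new ingredient is a length–area estimate for preimages of the Siegel disk, which needs no control of the free critical orbit. It shows that periodic drop-chains land for every quadratic rational map with a fixed bounded type Siegel disk.

## 1. Introduction

### 1.1. Mating and definitions

Mating, introduced by Douady and Hubbard, builds a map of the sphere by gluing two filled Julia sets along their boundaries. Let $f$ and $g$ be monic centered quadratic polynomials with connected, locally connected Julia sets, and let $\mathbb T=\mathbb R/\mathbb Z$. We measure external angles counterclockwise for $f$ and *clockwise* for $g$. Let $\eta_f(t)$ and $\eta_g(t)$ be the landing points of the rays of angle $t$. *Ray equivalence* is the equivalence relation on $K(f)\sqcup K(g)$ generated by $\eta_f(t)\sim\eta_g(t)$.

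**Definition** (conformal mating). A quadratic rational map $F$ is a *conformal mating* of $f$ and $g$ if there are continuous maps $\phi_f:K(f)\to\widehat{\mathbb C}$ and $\phi_g:K(g)\to\widehat{\mathbb C}$ such that:

- they semiconjugate $f$ and $g$ to $F$ and are conformal in the interiors;
- their images cover $\widehat{\mathbb C}$;
- two points have the same image exactly when they are ray equivalent.

### 1.2. History and results

The central problem of the subject is the following (see [Jun17, Conjecture 2.4]).

**Question.** Are two such polynomials conformally mateable whenever they do not lie in conjugate limbs of the Mandelbrot set $M$, or at conjugate points of the boundary of the main cardioid?

The answer is positive for postcritically finite pairs, by work of Rees, Tan Lei and Shishikura ([Tan92], [Shi00]), and for geometrically finite pairs [HT04]. Matings with the basilica were constructed using puzzles by Luo [Luo95], Aspenberg–Yampolsky [AY09] and Dudko [Dud11].

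For a bounded type Siegel polynomial $f_\theta$, mateability is known with the following partners:

- $f_\nu$ with $\nu\ne-\theta$ of bounded type, and $z^2-2$, by Yampolsky–Zakeri [YZ01] (see also [BV06]);
- the basilica, by J. Yang [Yan14];
- $f_\nu$ with $\nu$ rational, by Fu–Yang [FY23];
- postcritically finite polynomials, by Fu–Zhang [FZ24].

We treat all partners in all limbs of $M$.

**Theorem A.** *Let $\theta$ be of bounded type. Let $g$ be a quadratic polynomial with connected, locally connected Julia set and without an irrationally indifferent fixed point. Then $f_\theta$ and $g$ are conformally mateable.*

There is no assumption on the critical orbit of $g$. For instance, $g$ may be any Yoccoz polynomial or the Feigenbaum polynomial. If the critical orbit is dense in $J(g)$, the mating has a locally connected Julia set that coincides with its postcritical set.

Together with [YZ01], Theorem A answers the Question for $f_\theta$ and every partner except $f_\nu$ with $\nu$ irrational of unbounded type. That case belongs to a question of Milnor [Mil04] and is not treated here. We also make no claim about uniqueness of the mating.

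### 1.3. Landing of drop-chains

As in [Luo95] and [AY09], we replace external rays by chains of Fatou components. Here these are preimages of the Siegel disk, and they touch at precritical points. The free critical orbit may accumulate on those points. Then neither the hyperbolic metric nor the contraction lemma of [WYZZ21] shows that a chain lands. For Siegel polynomials one has the basin of infinity as an additional tool ([Yan20], [DY25]), but our maps have no such basin.

**Theorem B.** *For a quadratic rational map with a fixed bounded type Siegel disk, every periodic drop-chain lands at a repelling or parabolic periodic point.*

Drop-chains are defined in §2. The proof rests on the inequality $\operatorname{diam}(B')^2\le Cn\operatorname{area}(B')$ for $n$-th pullbacks $B'$ of a fixed drop. We use the fact that exponentially small disks cannot return quickly, an idea familiar from [Prz93].

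Theorem B makes puzzles survive in limits. We construct a parameter whose free critical value lies in any prescribed drop, and obtain the candidate mating from limits of these parameters. If $g$ is renormalizable, we then adjust the hybrid class by the theory of [DH85]. Otherwise, a holomorphic motion transfers the contraction of [WYZZ21] from the approximating maps to their limit.

### 1.4. Organization of the paper

In §2 we prove Theorem B. In §3 we construct the approximating parameters and their puzzles, and prove a compactness statement. The candidate mating is found in §4. In §5 we show that its limbs shrink and prove Theorem A.

## 2. Drop-chains of Siegel rational maps

In this section we transport the combinatorics of $f_\theta$ to rational maps and prove Theorem B.

### 2.1. Drops of the Siegel polynomial

Let $f$ be the monic centered form of $f_\theta$, with Siegel disk $\Delta$ and critical value $v_f$. Write $\eta=\eta_f$. We recall some facts from [Pet96] and [YZ01].

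The components of the interior of $K(f)$ are Jordan domains, called *drops*. The *depth* of a drop $U$ is the least $n$ with $f^n(U)=\Delta$. Its *center* is the corresponding preimage of the Siegel point.

Each $U\ne\Delta$ touches one drop of smaller depth, its *parent*, at an iterated preimage of $0$, its *root*. There are no other contacts between drops. The disk $\Delta$ has one child $U_n$ of each depth $n\ge1$, and $U_1=-\Delta$.

The *limb* $L(U)$ is the closure of the union of $U$ and its descendants. The two rays landing at the root cut off an open arc of angles $I(U)$, the *wake* of $U$. Limbs and wakes shrink as the depth tends to infinity. Every angle of a point of $\partial U$ is a limit of wakes of children of $U$.

Put $T_n=f^{-n}(\overline\Delta)$ and $T_\infty=\bigcup T_n$. A point of $K(f)\setminus T_\infty$ has a single angle $t$. It is the end of the *chain* $C_t$, the union of $\overline\Delta$ and the closed drops whose wakes contain $t$. This applies to all rational $t$. We write $[x,y]$ for the arc in $K(f)$ from $x$ to $y$ that crosses drops along radii.

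If $\Theta$ is a cycle of period $q\ge2$ under doubling, then

$$\Theta\subset I(U_1)\cup\dots\cup I(U_q),\quad\text{and }\Theta\text{ meets both }I(U_1)\text{ and }I(U_2).\tag{2.1}$$

Indeed, doubling maps $I(U_{j+1})$ onto $I(U_j)$, and the only cycle in the half circle $I(U_1)$ is $\{0\}$.

### 2.2. Markings

Let $\lambda=e^{2\pi i\theta}$ and

$$F_a(z)=\lambda^{-1}(z+1/z+a),\qquad a\in\mathbb C .$$

The critical points are $c_1=1$ and $c_2=-1$, with critical values $v_1$ and $v_2$. The deck involution is $\iota(z)=1/z$. We often write $F$ for $F_a$, and $\mathcal P(F)$ for its postcritical set.

Let $\Delta_a$ be the Siegel disk at $\infty$. By the Main Theorem of [Zha11], $\partial\Delta_a$ is a $K$-quasicircle containing a critical point, with $K$ independent of $a$. Set

$$\Omega=\{a:c_2\notin\partial\Delta_a\}\ \subset\ \Omega^+=\{a:c_1\in\partial\Delta_a\}.$$

For $a\in\Omega^+$, let $\phi_a:\overline\Delta\to\overline{\Delta_a}$ be the conformal conjugacy with $\phi_a(0)=c_1$.

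**Lemma 2.1.** *The set $\Omega^+$ is closed and $\Omega$ is open. The map $\phi_a$ depends continuously on $a\in\Omega^+$ in the uniform topology, and holomorphically on $a\in\Omega$.*

*Proof.* By Siegel's theorem, $\Delta_a$ contains a neighborhood of $\infty$ that is locally uniform in $a$. It is disjoint from $\iota\Delta_a$. Hence, if $a_k\to a$, the linearizing maps of the $K$-quasidisks $\Delta_{a_k}$ subconverge uniformly to an embedding of $\overline{\mathbb D}$. The limit linearizes $F_a$ and has a critical point on the boundary of its image. So this image is $\overline{\Delta_a}$. This proves everything except holomorphy. That follows from $\phi_a(f^n(0))=F_a^n(c_1)$, the density of the critical orbit in $\partial\Delta$, and the Poisson formula. ∎

**Definition** (trees and markings). A *tree* is a connected, forward invariant union $T\supset T_1$ of closed drops. A *marking* of $F_a$ on $T$ is a map $\phi:T\to\widehat{\mathbb C}$ that extends $\phi_a$, is continuous on each closed drop, and satisfies

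$$\phi\circ f=F_a\circ\phi,\qquad \phi(-x)=\iota\phi(x)\ \text{ whenever }\pm x\in T .$$

The image of a chain is a *drop-chain*. It *lands* if its closed drops converge to a point. In that case we extend $\phi$ to the end of the chain.

A marking embeds each closed drop and maps its interior conformally onto a Fatou component containing no critical point.

**Lemma 2.2.** *If $\phi(x)=\phi(y)$ and $x\ne y$, then the orbit of $\phi(x)$ contains $c_2$. In particular, distinct drops go to distinct Fatou components, and $\phi^{-1}(v_2)\cap T$ has at most one point.*

*Proof.* Since $\phi$ is injective on $\overline\Delta$, there is a last $j$ with $f^j(x)\ne f^j(y)$. These two points are opposite, so their common image is fixed by $\iota$ and is critical. If it is $c_1$, apply the same argument to the distinct points $f^{j+1}(x)$ and $v_f$. This gives a critical point in the orbit of $v_1$, which must be $c_2$. For the last assertion, note that $c_2$ cannot be periodic when $v_2\in\phi(T)$. ∎

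Let $a\in\Omega$. Starting from $T_1$, we extend $\phi_a$ one drop at a time. Suppose it is defined on $f(U)$ and on the parent of $U$, and that $v_2\notin\phi_a(f(\overline U))$. Then the closed disk $\phi_a(f(\overline U))$ contains no critical value, so there is a unique lift to $\overline U$ that matches at the root.

This produces a largest tree $T(a)$ carrying a marking that omits $c_2$. This marking is unique and injective, and we still call it $\phi_a$. Finite subtrees of $T(a)$ persist and move holomorphically near $a$. If $F^{n-1}(v_2)\notin\overline{\Delta_a}$, then $T_n\subset T(a)$ and $\phi_a(T_n)=F^{-n}(\overline{\Delta_a})$.

### 2.3. Contraction properties

A family of pullbacks *shrinks* if their diameters tend to zero uniformly as the number of iterates tends to infinity.

**Lemma 2.3.**

(a) *Let $V\Subset V'$ be Jordan domains, with $V'$ not contained in a rotation domain. The pullbacks of $V$ that lie in pullbacks of $V'$ of degree at most $d$ shrink.*

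(b) *Suppose $\mathcal P(F)\setminus\partial\Delta_a$ is at positive distance from $\partial\Delta_a$. Let $V\subset\widehat{\mathbb C}\setminus\overline{\Delta_a}$ be a Jordan domain, not contained in a rotation domain, with $\overline V\cap\mathcal P(F)\subset\partial\Delta_a$. Then the pullbacks of $V$ shrink.*

(c) *Let $D\subset\widehat{\mathbb C}\setminus\overline{\Delta_a}$ be a simply connected domain that is a finite union of arbitrarily small Jordan domains. If $c_2$ is strictly preperiodic or its orbit meets $\partial\Delta_a$, then the univalent pullbacks of $D$ shrink.*

(d) *Suppose $c_2$ lies in a parabolic basin. Then there are closed Jordan petals, one for each immediate basin, that cover $\mathcal P(F)\setminus\partial\Delta_a$ and meet $J(F)$ only in the parabolic cycle, such that the conclusion of (c) holds whenever $D$ avoids them.*

*Proof.* Part (a) is the Shrinking Lemma of [LM97]. Part (b) is the Main Lemma of [WYZZ21], together with (a) when $\overline V\cap\mathcal P(F)=\emptyset$. In (c), only finitely many postcritical points lie outside $\overline{\Delta_a}$. Write $D$ as a finite union of small Jordan domains, and apply (a) to those near these points and (b) to the others. Part (d) follows in the same way from [FY23, Corollary 2.6 and Lemma 2.7]. ∎

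### 2.4. Proof of Theorem B

Let $\phi$ be a marking on a tree $T\supset C_t$, where $t$ has period $m$. Let $B_0=\Delta_a,B_1,\dots$ be the images of the successive drops of $C_t$. There is $r\ge1$ with $F^m(B_{j+r})=B_j$ for all $j$. The continua

$$E_n=\bigcup_{j=2}^{r+2}\overline{B_{nr+j}}$$

satisfy $F^m(E_{n+1})=E_n$ and $E_n\cap E_{n+1}\ne\emptyset$. They lie in the bounded set $\mathbb C\setminus\Delta_a$.

**Step 1** (Small segments). We show that $\liminf\operatorname{diam}E_n=0$.

If the orbit of $c_2$ meets $\partial\Delta_a$ or a parabolic basin, then Lemma 2.3(c),(d) with $D=\iota\Delta_a$ even gives $\operatorname{diam}E_n\to0$.

Otherwise $\phi$ omits $c_2$. Fix $B=B_j$ with $j\ge2$. It is a quasidisk whose closure misses $\overline{\Delta_a}$. Suppose $F^n$ maps a member $B'$ of the chain onto $B$, and let $h:\overline B\to\overline{B'}$ be the inverse map. We claim that for large $n$,

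$$\operatorname{diam}(B')^2\le Cn\operatorname{area}(B').\tag{2.2}$$

Here and below, constants depend only on $F$ and $B$.

The curve $\partial B$ contains no periodic point and is eventually mapped onto $\partial\Delta_a$. So the distance from $x\in\partial B$ to $F^i(x)$ is bounded below, uniformly in $x$ and $i\ge1$. Let $\Lambda>1$ be a spherical Lipschitz constant of $F$. Put $\rho=\Lambda^{-2n}$ and $D=\mathbb D(x,2\rho)$. For large $n$, the disk $D$ misses $\overline{\Delta_a}$, and

$$F^i(D)\cap D=\emptyset\qquad\text{for }1\le i\le n .$$

Consequently the first $n$ pullbacks of $D$ along any backward orbit are pairwise disjoint. None contains $c_1$, and at most one contains $c_2$. So every pullback of $D$ by $F^n$ has degree at most two.

Since $B$ is a quasidisk, there is a disk $W=\mathbb D(y,c\rho)$ that lies in $B\cap\mathbb D(x,\rho)$ and is joined to $x$ within this set. Koebe's theorem for proper maps of degree at most two gives

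$$|h(x)-h(y)|^2\le C\operatorname{area}h(W)\le C\operatorname{area}(B').$$

Moreover, $y$ is joined to a fixed point $y_0\in B$ by a chain of at most $C\log(1/\rho)\le C'n$ Whitney disks $W_i$ with bounded overlap. By Koebe's theorem and the Cauchy–Schwarz inequality,

$$|h(y)-h(y_0)|\le C\sum_i\big(\operatorname{area}h(W_i)\big)^{1/2}\le C\big(n\operatorname{area}(B')\big)^{1/2}.$$

Since $x\in\partial B$ was arbitrary, this proves (2.2).

The $B_j$ are disjoint, so (2.2) gives $\sum_n(\operatorname{diam}E_n)^2/n<\infty$. Hence the lower limit is zero.

**Step 2** (The limit point). A subsequence $E_{n_k}$ converges to a point $\zeta\in J(F)$ with $F^m(\zeta)=\zeta$.

If $\zeta$ is repelling, then once $E_n$ lies in a small linearization disk, $E_{n+1}$ is its image under the local inverse of $F^m$. So the chain lands at $\zeta$.

If $\zeta$ is parabolic, then $\operatorname{diam}E_n\to0$ by Step 1. The limit set of the chain is then a connected set of fixed points of $F^m$, so it is $\{\zeta\}$.

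Suppose $\zeta$ is a Cremer point. By Pérez-Marco [Pér97], it lies in an arbitrarily small nondegenerate full continuum $H$ with $F^m(H)=H$. Furthermore, the Riemann map of $\widehat{\mathbb C}\setminus H$ conjugates $F^m$ to a map that extends to an analytic circle diffeomorphism with irrational rotation number.

The sets $E_n$ miss $H$, because their orbits enter $\overline{\Delta_a}$. By Beurling's estimate, the images of $E_{n_k}$ under the Riemann map have diameters tending to zero. They approach the circle, and each contains a point together with its image. So the circle map has a fixed point, a contradiction. ∎

### 2.5. Stability and extension of markings

By Theorem B, every drop-chain of rational angle lands.

**Lemma 2.4.** *Let $a_k\to a$, and let $\phi_k$ be markings of $F_{a_k}$ on a tree $T$.*

(a) *A subsequence converges, uniformly on each closed drop, to a marking $\phi$ of $F_a$.*

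(b) *Let $t$ be rational and $C_t\subset T$. If the periodic chains in the orbit of $\phi(C_t)$ land at repelling points, then this convergence is uniform on $\overline{C_t}$.*

*Moreover, if a periodic chain lies in $T(a)$ and lands at a repelling point, then the same holds near $a$, and the closed chain moves holomorphically.*

*Proof.* Equicontinuity holds on $\overline\Delta$ by Lemma 2.1. It passes from $f(U)$ to $U$, because components of preimages of small sets are uniformly small. This proves (a).

For a periodic chain with a repelling landing point, some $E_n$ lies in a small linearization disk. This persists under perturbation, and the rest of the chain is obtained by the local inverse branch. The remaining assertions follow, after taking preimages when $t$ is strictly preperiodic. ∎

We say that *limbs shrink* for a marking $\phi$ on $T_\infty$ if $\operatorname{diam}\phi(L(U)\cap T_\infty)\to0$ as the depth of $U$ tends to infinity. In that case the compositions of $\phi$ with the natural retractions $K(f)\to T_n$ converge uniformly. So $\phi$ extends to a continuous semiconjugacy on $K(f)$, whose image is closed and backward invariant. Therefore

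$$\gamma=\phi\circ\eta:\mathbb T\to J(F)\ \text{ is onto},\qquad \gamma(2t)=F(\gamma(t)),\qquad \gamma(t+\tfrac12)=\iota\gamma(t).\tag{2.3}$$

**Lemma 2.5.** *Suppose $T(a)=T_\infty$. Let $G$ be the closure of the union of a cycle of periodic chains. Let $\Gamma\supset\phi_a(G)$ be a compact set such that $\Gamma\setminus\phi_a(G)$ misses $\phi_a(T_\infty)$. If the components of $\widehat{\mathbb C}\setminus F^{-n}(\Gamma)$ shrink, then limbs shrink.*

*Proof.* Choose $n$ so that these components have diameter less than $\varepsilon$, and put $G'=f^{-n}(G)$. Since $\phi_a$ is continuous on $G'$, every deep limb $L$ satisfies $\operatorname{diam}\phi_a(L\cap G')<\varepsilon$.

Any other point of $L\cap T_\infty$ lies in a limb $L'\subset L$ that meets $G'$ at most at its root, where either $L'=L$ or that root is in $G'$. By injectivity, the image of $L'\cap T_\infty$ minus the root is a connected set disjoint from $F^{-n}(\Gamma)$. Hence $\operatorname{diam}\phi_a(L\cap T_\infty)\le3\varepsilon$. ∎

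## 3. Captures and puzzles

In this section we construct parameters with prescribed finite combinatorics and study their limits.

### 3.1. Capture parameters

Let $y$ lie in a drop $U$ of depth $m\ge1$. We call $a\in\Omega$ a *capture at $y$* if $\overline U\subset T(a)$ and $v_2=\phi_a(y)$. Then $T(a)$ contains $T_m$. It also contains every chain $C_t$ for which no angle $2^jt$ with $j\ge1$ lies in $I(U)$.

**Proposition 3.1.** *There is a capture at the center of every drop $U\ne\Delta$.*

*Proof.* We combine a count with rigidity. The rational function $z_k(a)=F_a^k(v_2)$ is asymptotic to $(\lambda^{-1}+\dots+\lambda^{-k-1})a$ at infinity, and this coefficient is nonzero. The finite poles of $z_{k+1}$ are the zeros and finite poles of $z_k$, with the same multiplicities. By induction, $z_k$ has $2^k$ zeros, counted with multiplicity.

Each zero is a capture at the center of one of the $2^k$ drops of depth $k+1$. So it suffices to show that the zeros are simple and belong to different drops.

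Let $a$ and $a'$ be captures at the same point $y$, of depth $k+1$. Extend $\phi_{a'}\circ\phi_a^{-1}$ from the quasidisk $\Delta_a$ to a quasiconformal map of the sphere. Suppose such a map agrees with $\phi_{a'}\circ\phi_a^{-1}$ on $\phi_a(T_j)$, where $j\le k$. Adjust it in the connected complement so that it matches the two values of $v_2$, and lift it. The lift agrees with $\phi_{a'}\circ\phi_a^{-1}$ on $\phi_a(T_{j+1})$.

From $j=k+1$ on, the critical values match without adjustment, so further lifts have the same dilatation. They stabilize on each preimage of $\Delta_a$, and these preimages are dense. The limit is a quasiconformal conjugacy that is conformal on the Fatou set. Scaling its Beltrami coefficient gives a path from $a$ to $a'$ consisting of captures at $y$.

Near a zero of $z_k$, the function $y(a)=\phi_a^{-1}(v_2)$ is holomorphic and has the same local degree as $z_k$. Its level sets are discrete, so the path above is constant. Thus $y(a)$ is injective near each zero, and different zeros belong to different drops. ∎

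Consider a cycle of a quadratic polynomial with at least two periodic rays landing at each point. The sets of angles of these points form its *portrait*. We use three facts from [Mil00a] about its *characteristic arc* $I$:

- it contains no angle of the portrait;
- the corresponding sector contains the critical value;
- each set of the portrait lies in one component of $\mathbb T\setminus2^{-1}I$.

**Lemma 3.2.** *Let $a$ be a capture at $y\in U$, where $\overline{I(U)}\subset I$. Then the chains with angles in any one set of the portrait land at a common repelling point.*

*Proof.* These chains lie in $T(a)$. They land at repelling points by Theorem B, since $F$ has no parabolic cycle.

Let $m$ be the depth of $U$. The disk $D=\widehat{\mathbb C}\setminus\phi_a(T_m)$ contains no critical value, so $F$ has two inverse branches $h_0,h_1:D\to D$. Their images are separated by the Jordan curve $\Sigma=F^{-1}(\phi_a([v_f,y]))$.

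Let $\pm x$ be the preimages of the root of $U$. Then $\Sigma$ consists of $\phi_a([-x,x])$ and an arc through the Fatou component of $c_2$. A chain of the portrait leaves $[-x,x]$ on the side determined by the component of $\mathbb T\setminus2^{-1}\overline{I(U)}$ containing its angle. Its image does not meet $\Sigma$ again.

So two chains from the same set have landing points with the same itinerary with respect to $h_0(D)$ and $h_1(D)$. These points are fixed by the same composition of $h_0$ and $h_1$. By the Schwarz lemma they coincide. ∎

**Lemma 3.3.** *Let $\Theta$ be a cycle of period $q\ge2$. The set of $a\in\Omega$ for which the chains of $\Theta$ lie in $T(a)$ and land at a common point is bounded.*

*Proof.* In the coordinate $w=z/a$, the map is $\varrho(w)+1/(\lambda a^2w)$, where $\varrho(w)=(w+1)/\lambda$ is an irrational rotation. Choose $\delta$ so that the disks $N_j=\mathbb D(\varrho^{-j}(0),2^j\delta)$, $0\le j\le q$, have disjoint closures. For large $a$,

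$$F^{-1}(N_j)\subset N_0\cup N_{j+1}\qquad(j<q).$$

We claim that $\iota\overline{\Delta_a}\subset N_0$ for large $a$. Otherwise, along a sequence $a\to\infty$, these $K$-quasidisks, which contain $0$, would contain a fixed round disk. Choose a point of that disk whose $\varrho$-orbit avoids $0$. It returns to the disk under $\varrho$, and hence under $F$ for large $a$. This is impossible, because its image lies in $\Delta_a$.

The two preimages of a point $w$ have sum $\varrho^{-1}(w)$. If $w\in\partial\Delta_a$, one of them lies in $\iota\overline{\Delta_a}\subset N_0$. By induction, the root of $U_{j+1}$ is mapped into $N_j$ for $j<q$.

A second induction, on depth, shows that every closed drop of our chains that lies in $L(U_{j+1})$ is mapped into $N_j$. Indeed, its image is connected, lies in the union of the $N_i$ by the displayed inclusion, and has its root in $N_j$. By (2.1), one chain lands in $\overline{N_0}$ and another in $\overline{N_1}$. ∎

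**Corollary 3.4.** *Suppose $\overline{I(U)}$ lies in the characteristic arc of the portrait of a fixed point. Then the captures at points of $U$ form a bounded set, and there is a capture at every point of $U$.*

*Proof.* They form an open set, which is bounded by Lemmas 3.2 and 3.3. By Lemma 2.4(a), the holomorphic map $a\mapsto\phi_a^{-1}(v_2)$ from this set to $U$ is proper. The set is nonempty by Proposition 3.1, so the map is onto. ∎

### 3.2. Puzzles

Until the last proof of the paper, $g$ is as in Theorem A and has two repelling fixed points. Let $v_g$ be its critical value and $\alpha_g$ its dividing fixed point. The angles of $\alpha_g$ form a cycle $\Theta$ of period $q\ge2$. Put $\Theta_n=2^{-n}\Theta$ and $\Theta_\infty=\bigcup\Theta_n$.

The closed rays of $g$ with angles in $\Theta_n$ cut the plane into open *pieces* of depth $n$. Their landing points are *vertices*. For a piece $Y$, let $I(Y)$ be the closure of the set of angles of rays in $Y$. The two ends of each complementary arc of $I(Y)$ land at a common vertex. Let $Y_n$ be the piece of depth $n$ containing $v_g$, when there is one.

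Let $G_n$ be the closure of $\bigcup_{t\in\Theta_n}C_t$. Then $G_n=f^{-n}(G_0)$.

**Definition** (realization). A parameter $a\in\Omega$ *realizes depth $n$* if:

- the chains with angles in $\Theta_n$ lie in $T(a)$;
- two of them land together exactly when the corresponding rays of $g$ do;
- the common landing point $\alpha$ of the chains of $\Theta$ is repelling.

Glue the planes of $f$ and $g$ along their circles at infinity. The closed rays with angles in $\Theta_n$ form finitely many disjoint stars. Collapsing each star gives a sphere $S_n$.

If $a$ realizes depth $n$, then $\phi_a$ embeds the image of $G_n$ in $S_n$ into $\widehat{\mathbb C}$. It preserves orientation on drops, only two drops meet at a point, and the cyclic order of chains at a vertex is dictated by their order around the tree. So it extends to an orientation preserving homeomorphism $H_n:S_n\to\widehat{\mathbb C}$.

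Hence the complementary components of $\Gamma_n=\phi_a(G_n)=F^{-n}(\Gamma_0)$ correspond bijectively to the pieces $Y$ of depth $n$. We call them the *pieces* of $F$, write them as $P(Y)$, and put $P_n=P(Y_n)$. The correspondence respects inclusions, dynamics and degrees. Moreover,

$$\partial P(Y)=\phi_a\big(G_n\cap\eta(I(Y))\big),\qquad \phi_a\big(T(a)\cap\eta(I(Y))\big)\subset\overline{P(Y)} .\tag{3.1}$$

Every drop of $T(a)$ with wake in $I(Y)$ is mapped into $P(Y)$. These inclusions hold because a limb attached to $G_n$, with its root removed, has connected image disjoint from $\Gamma_n$.

By (2.1), the two angles of a root joining two drops of $G_0$ lie in different components of $\mathbb T\setminus\Theta$. So the pieces of $F$ of depth $0$ are Jordan domains. Also by (2.1), $\Theta$ meets both half circles cut out by the angles of $0$. Since $I(Y_0)$ is the closed characteristic arc of $\Theta$, it follows that

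$$v_f\notin\eta(I(Y_0)),\qquad v_1\notin\overline{P_0}.\tag{3.2}$$

Pulling back, all pieces of $F$ are Jordan domains.

**Lemma 3.5.** *Suppose $a$ realizes depth $n$. If $v_2\in P_n$, or if $v_g$ and $v_2$ are corresponding vertices, then $a$ realizes depth $n+1$.*

*Proof.* We may arrange that $H_n(v_g)=v_2$. The maps $f$ and $g$ induce a double cover $S_{n+1}\to S_n$ branched over $v_f$ and $v_g$. So $H_n$ lifts to a homeomorphism $S_{n+1}\to\widehat{\mathbb C}$ equal to $\phi_a$ on $\Delta$. By uniqueness of lifts on drops, it equals $\phi_a$ on $G_{n+1}$. ∎

By Lemmas 2.4 and 3.5, the condition "$a$ realizes depth $n$ and $v_2\in P_n$" is open. By Lemmas 3.2 and 3.5, it holds for every capture at a point of a drop $U$ with $\overline{I(U)}\subset\operatorname{int}I(Y_n)$.

### 3.3. Limits of puzzles

**Proposition 3.6.** *Let the parameters $a_k$ realize depth $0$. Assume one of the following:*

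(i) *there are distinct periodic angles $s,s'\notin\Theta$ whose chains lie in $T(a_k)$ and land together for all $k$;*

(ii) *each $F_{a_k}$ has a cycle of period $q$, and the multipliers converge in $\overline{\mathbb D}\setminus\{1\}$.*

*Then, along a subsequence, $a_k\to a\in\Omega^+$ and the markings converge to a marking $\phi$ whose chains of angles in $\Theta$ land at a common repelling point $\alpha$.*

*Proof.* The limits exist by Lemmas 3.3 and 2.4. We may assume that the common landing points $\alpha_k$ converge to a finite fixed point $\alpha$. If the limit chains land at repelling points, Lemma 2.4(b) finishes the proof.

Otherwise, by Theorem B, they land on a parabolic cycle. Then $c_2$ lies in its basin, so $a\in\Omega$ and $T(a)=T_\infty$. By the Fatou–Shishikura inequality, every cycle other than this one and $\infty$ is repelling. Let $\Gamma$ be the union of $\phi_a(G_0)$ and the petals of Lemma 2.3(d). It is connected and contains $\mathcal P(F)$, and Lemma 2.3(d) applies to its finitely many complementary components. By Lemma 2.5, limbs shrink, so (2.3) holds.

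Suppose $\alpha$ is repelling. By (2.3), doubling is injective on the nonempty compact forward invariant set $\gamma^{-1}(\alpha)$. So this set contains a periodic angle $u$ [Mil06, Lemma 18.8], and $u\notin\Theta$. By Lemma 2.4, for large $k$ the chains of the cycle of $u$ land at $\alpha_k$, together with those of $\Theta$. Then doubling preserves the cyclic order on the union of two cycles. This is impossible, since doubling has only one cycle of each rotation number [BS94].

Hence $\alpha$ is the parabolic point. In case (ii), $F_a$ would have a third non-repelling cycle, which is impossible.

In case (i), $F_a$ is the mating of $f_\theta$ with some $f_\nu$, $\nu\in\mathbb Q$, by [FY23, Theorem A]. In that mating, the only periodic angles identified with other periodic angles are those of the parabolic point, and these must form $\Theta$. So $\gamma(s)$ and $\gamma(s')$ are distinct repelling points. This contradicts (i), by Lemma 2.4(b). ∎

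For the limit marking, and for $t\in\Theta_\infty$ whose chain lies in its domain,

$$\phi(\eta(t))=\alpha\ \Longrightarrow\ t\in\Theta.\tag{3.3}$$

Otherwise, pushing forward would give $\iota\alpha=\alpha$, so $\alpha$ would be critical.

**Lemma 3.7.** *In Proposition 3.6, suppose all $a_k$ realize depth $n$, and let $Y$ be a piece of depth $n$.*

(a) *If a point of $\phi(G_n)$ is a limit of points of the sets $\overline{P(Y)}$ for $F_{a_k}$, then it belongs to $\phi(G_n\cap\eta(I(Y)))$.*

(b) *If $v_2\in P_n$ for all $a_k$ and $v_2(a)\notin\phi(G_n)$, then $a$ realizes depth $n+1$ and $v_2(a)\in P_n$.*

*Proof.* The markings converge uniformly on $G_n$. In (a), the point is also a limit of points outside the open pieces. So it is a limit of their boundary points, and (3.1) applies.

In (b), we have $a\in\Omega$ and $\phi=\phi_a$ on $G_n$, so $a$ realizes depth $0$. If it realizes depth $j\le n$, then uniform convergence of the boundaries gives $v_2(a)\in P_j$. Now apply Lemma 3.5. ∎

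## 4. The candidate map

In this section we choose the parameter $a$ for which $F_a$ will be the mating.

A *nest* is a decreasing sequence of pieces, one of each depth. Its *fiber* is the intersection of their closures, intersected with $K(g)$ in the case of $g$. The dynamics acts on nests. If the orbit of $v_g$ avoids $\alpha_g$, put $I_*=\bigcap I(Y_n)$. There are four cases.

- **Case 1.** The orbit of $v_g$ hits $\alpha_g$.
- **Case 2.** The nest $(Y_n)$ is not periodic, and $\eta(I_*)$ meets $T_\infty$.
- **Case 3.** The nest $(Y_n)$ is not periodic, and $\eta(I_*)$ misses $T_\infty$.
- **Case 4.** The nest $(Y_n)$ is periodic.

We use Yoccoz's theorem ([Hub93], [Mil00b]) in the following form. In Cases 1–3, all cycles of $g$ are repelling and all fibers are points. In Case 4, the fiber $K_*$ of $(Y_n)$ is the filled Julia set of a quadratic-like restriction of an iterate of $g$, and every nest that is never mapped to $(Y_n)$ has a one-point fiber. The proof of Lemma 5.2 below also gives this last assertion.

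### 4.1. The non-periodic cases

**Proposition 4.1.** *In Cases 1–3, let $t_0$ be an angle of $v_g$, chosen with $\eta(t_0)\in T_\infty$ in Case 2. There are captures $a_k\to a$, whose markings converge to a marking $\phi$ as in Proposition 3.6, such that:*

1. *in Case 1, $a$ realizes all depths and $v_2=\phi(\eta(t_0))$;*
2. *in Case 2, each depth is realized by $a_k$ for large $k$, and $v_2(a)=\phi(\eta(t_0))$;*
3. *in Case 3, the $a_k$ are captures at centers, $a$ realizes all depths with $v_2\in P_n$, and $\overline{P_n}\cap\Gamma_0=\emptyset$ for large $n$.*

*Proof.* All cycles of $g$ are repelling, so $g$ lies in a subwake of the period $q$ satellite component of its limb. Hence $t_0$ lies in the characteristic arc of a second portrait, different from that of $\alpha_g$ [Mil00a]. We take captures in drops $V_k$ whose wakes converge to $t_0$. By Lemma 3.2, condition (i) of Proposition 3.6 holds for large $k$.

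*Case 1.* Let $m\ge1$ be minimal with $t_0\in\Theta_m$. Take captures at the centers of the drops of $C_{t_0}$. For large $k$ they realize depth $m$. Uniform convergence on $G_m$ gives $v_2=\phi(\eta(t_0))$. Then $F^{m-1}(v_2)=\iota\alpha\notin\phi(G_0)$. By Lemma 3.7(b), $a$ realizes depth $m$. By Lemma 3.5, it realizes all depths.

*Case 2.* Let $\eta(t_0)\in\partial V$ for a drop $V$. Choose the $V_k$ among the children of $V$, with roots $x_k$. By Corollary 3.4 and Lemma 2.4(a), we can choose a capture $a_k$ at a point of $V_k$ so close to $x_k$ that $|v_2(a_k)-\phi_{a_k}(x_k)|<1/k$. Uniform convergence on $\overline V$ gives $v_2(a)=\phi(\eta(t_0))$.

*Case 3.* Take captures at centers, and fix $n$. The set $\eta(I_*)$ misses $G_n$, so $\eta(I(Y_{n'}))$ misses $G_n$ for some $n'>n$.

Suppose $v_2=\phi(x)$ with $x\in G_n$. By Lemma 3.7(a), also $v_2=\phi(y)$ with $y\in G_{n'}\setminus G_n$. If the orbit of $v_2$ meets $\overline{\Delta_a}$, then $x,y\in T_\infty$, which contradicts Lemma 2.2. Otherwise both points are ends of chains and $F^n(v_2)=\alpha$, which contradicts (3.3).

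So Lemma 3.7(b) applies for every $n$. Finally, (3.1) and (3.3) give $\overline{P_{n'}}\cap\Gamma_n=\emptyset$. ∎

### 4.2. The periodic case

In Case 4, let $p$ be the period of the nest $(Y_n)$.

- If $\alpha_g\notin K_*$ (the *primitive* case), choose $N$ so that $\alpha_g\notin\overline{Y_N}$ and $g^p:Y_{N+p}\to Y_N$ has degree two.
- Otherwise (the *satellite* case), $p=q$ and we take $N=0$. Then $Y_q$ has two vertices: $\alpha_g$, and a point that first reaches $\alpha_g$ at time $q$.

Put $m=N+p$. The set $I_*$ consists of the angles whose orbits under multiplication by $2^p$ stay in $I(Y_m)$. Every $f^p$-orbit in $\partial\Delta$ is dense, so (3.2) gives $\eta(I_*)\cap T_\infty=\emptyset$.

By Douady's description of tuning (see [Mil00a]), there is a continuous monotone map $\tau:\mathbb T\to\mathbb T$ with the following property. For $t\in I_*$, the ray of $g$ of angle $t$ converges to the prime end of $K_*$ whose angle after straightening is $\tau(t)$. Each periodic angle is the image under $\tau$ of a periodic angle in $I_*$, and $0$ is the image of two of them. The ends of each complementary arc of $I_*$ land together, so $\partial K_*=\eta_g(I_*)$ is locally connected.

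**Proposition 4.2.** *In Case 4, some $a$ realizes all depths with $v_2\in P_n$ and has the following properties. The set $K_a=\bigcap\overline{P_n}$ is the filled Julia set of a quadratic-like restriction of $F^p$, and it avoids all preimages of $\overline{\Delta_a}$. There is a hybrid conjugacy $\psi:K_*\to K_a$. For $t\in I_*$ and $x_k\in T_\infty$,*

$$x_k\to\eta(t)\ \text{ and }\ \operatorname{dist}(\phi_a(x_k),K_a)\to0\quad\Longrightarrow\quad\phi_a(x_k)\to\psi(\eta_g(t)).\tag{4.1}$$

*Proof.* For $a$ realizing depth $m$, put $R=F^p$. Let $K_a$ be the set of points whose $R$-orbits stay in $\overline{P_m}$. Let $\mathcal M$ be the set of such parameters with $v_2\in K_a$.

**Step 1** (Quadratic-like restrictions). Let $a\in\mathcal M$. The map $R:\overline{P_m}\to\overline{P_N}$ is a double cover branched over $v_2$, so $K_a$ is a full continuum. By (3.2), it avoids all preimages of $\overline{\Delta_a}$. In particular $T(a)=T_\infty$. It follows that $K_a\subset P_m$ in the primitive case, and that $K_a$ meets $\partial P_q$ only at the two vertices in the satellite case.

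Let $\mathcal V$ be a small neighborhood of $K_a$. For $a$ and all nearby parameters, an $R$-orbit that stays in $\mathcal V$ stays in $\overline{P_m}$. This is clear in the primitive case. In the satellite case, a point of $\mathcal V\setminus\overline{P_q}$ is close to a vertex, so its image is close to $\alpha$ and outside $\overline{P_0}$. Near $\alpha$, the map $R$ preserves the complement of $\overline{P_0}$. So the orbit reaches a fixed fundamental annulus around $\alpha$ at a point outside $P_0$, and there it has left $\mathcal V$.

The same local picture shows that $K_a$ is a component of $R^{-1}(K_a)$. Uniformizing its complement turns $R$ into an analytic double covering of the circle. No orbit off the circle stays close to it, so all its cycles are repelling. By Mañé's theorem [Mañ85] it is expanding.

Hence $R$ has a quadratic-like restriction with filled Julia set $K_a$. These restrictions form an analytic family near $a$, whose connectedness locus coincides locally with $\mathcal M$. Let $\chi:\mathcal M\to M$ be the straightening map. In the satellite case it omits $1/4$, because $\alpha$ is repelling.

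**Step 2** (Prime ends). Let $a\in\mathcal M$. Choose $u\in I_*$ with $2^pu=u$, and let $A_j$ be the set of the $2^j$ angles $t\in I_*$ with $2^{pj}t=u$.

For $t\in A_j$, the image of the arc from the center of $\Delta$ to $\eta(t)$ ends in $K_a$, by (3.1), and is otherwise disjoint from $K_a$. For $t=u$ it represents the fixed prime end. The tails for $t\in A_j$ are the $2^j$ lifts of this tail under $R^j$. So they represent the $2^j$ preimages of the fixed prime end, in the cyclic order dictated by the tree. The same description holds for the rays of $g$. Hence the arc of angle $t\in\bigcup A_j$ represents the prime end $\tau(t)$.

Now let $t\in I_*$. Choose $t_1,t_2\in\bigcup A_j$ on either side of $t$, with $\tau(t_1)$ and $\tau(t_2)$ close to $\tau(t)$. Then $\phi_a([\eta(t_1),\eta(t_2)])$ is a crosscut of $\widehat{\mathbb C}\setminus K_a$. The points of $T_\infty$ near $\eta(t)$ are mapped to the side that faces the short arc of prime ends. Therefore, under the hypotheses of (4.1), $\phi_a(x_k)$ converges to the prime end $\tau(t)$.

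In particular, let $t\in I_*$ be periodic. By Lindelöf's theorem, its chain lands at the point of $K_a$ that corresponds to the landing point of the ray $\tau(t)$ of $z^2+\chi(a)$.

**Step 3** (Closedness). Suppose the $a_k$ realize depth $m$ and converge as in Proposition 3.6. Suppose also that, for each $j$, we have $R^j(v_2)\in\overline{P_m}$ for all large $k$. We claim that the limit $a$ belongs to $\mathcal M$.

By Lemma 3.7(b), it suffices to show that $v_2\notin\phi(G_{m-1})$. If this fails, then by Lemma 3.7(a) the $R$-orbit of $v_2$ lies in the compact set $X=\phi(G_m\cap\eta(I(Y_m)))$.

If the orbit meets $\partial\Delta_a$, then $X\supset\partial\Delta_a$. This contradicts (3.2), since by Lemma 2.2 all but countably many points of $\partial\Delta_a$ have a single preimage under $\phi$.

Otherwise $F^{m-1}(v_2)=\alpha$ and $\alpha\in X$. By (3.3), we are in the satellite case and $v_2=\alpha$. This is impossible, because $\alpha$ is a non-critical preimage of itself. The claim is proved.

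It follows that $\mathcal M\neq\emptyset$. Indeed, choose $t_0\in I_*\setminus\Theta_\infty$ in the characteristic arc of the portrait obtained by tuning $\{1/3,2/3\}$. Then apply the claim to captures whose wakes converge to $t_0$.

**Step 4** (Surjectivity). In the primitive case let $E=M$. In the satellite case let $E$ be a closed limb of $M$, or the closed main cardioid minus $1/4$. Suppose $a_k\in\mathcal M$ and the points $\chi(a_k)\in E$ converge in $E$. Then Proposition 3.6 applies:

- in the primitive case, (i) holds by Step 2 for the two periodic angles with $\tau=0$;
- for a limb, (i) holds by Step 2 for two periodic angles whose images under $\tau$ are angles of the dividing fixed point;
- for the cardioid, (ii) holds because non-repelling multipliers are hybrid invariants.

By Step 3 and the continuity of $\chi$ [DH85], the set $\chi(\mathcal M)\cap E$ is closed in $E$, and the fibers of $\chi$ are compact.

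By [DH85, Chapter IV], near each point of $\mathcal M$ the straightening map is either constant, or has discrete fibers over $M$ and is open relative to $M$. The first alternative cannot occur, since the dichotomy would fail at a boundary point of the interior of a compact fiber. So $\chi(\mathcal M)$ is open in $M$.

Thus $\chi(\mathcal M)$ contains each of the connected sets $E$ that it meets. Every limb meets the cardioid, so $\chi(\mathcal M)$ is $M$ in the primitive case and $M\setminus\{1/4\}$ in the satellite case.

Choose $a\in\mathcal M$ with the same straightening as $g^p$ near $K_*$. The orbit of $v_2$ then avoids $\alpha$. By induction with Lemma 3.5, $a$ realizes every depth $n$ and the $R$-orbit of $v_2$ lies in $P_n$. Since $K_a$ is locally connected, Step 2 gives (4.1). ∎

## 5. Proof of Theorem A

Let $F=F_a$ and its marking $\phi$ on $T_\infty$ be given by §4. We first show that limbs shrink, and then verify the definition of mating.

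### 5.1. Shrinking of pieces and limbs

A nest $Q=(Q_n)$ of $F$ *visits* a piece at time $j$ if that piece belongs to the nest $F^jQ$.

**Lemma 5.1.** *In Case 3, every fiber of $F$ is a point.*

*Proof.* Let $\mathcal N_n$ be the family of pieces of depth $n$ whose closures meet $\Gamma_0$. Every nest $Q$ is covered by one of the following steps.

**Step 1** ($Q$ visits some $P_N$ only finitely often). After replacing $Q$ by a forward image, we may assume it never visits $P_N$. Let $\mathcal D$ be a small disk around $a$ on which depth $N$ is realized and $v_2\in P_N$. The set $\Gamma_N$ moves holomorphically over $\mathcal D$. By Słodkowski's theorem, this motion extends to a motion $\xi_b$ of the sphere.

Let $h$ be the inverse of $F^n$ on $Q_{N+n}$. It is a composition of inverse branches defined on pieces of depth $N$ other than $P_N$. For all $b\in\mathcal D$ these pieces contain no critical value, and their preimages miss $\Gamma_N$. So $h$ continues to a holomorphic family of univalent branches $h_b$.

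For distinct $x_n,y_n\in Q_{N+n}$, the functions

$$b\longmapsto h_b(\xi_b(F^nx_n))-h_b(\xi_b(F^ny_n))$$

are holomorphic, uniformly bounded and zero-free on $\mathcal D$. The disk $\mathcal D$ contains a capture $a_k$ at a center. At that parameter they tend to zero, by Lemma 2.3(c). By Hurwitz's theorem they also tend to zero at $a$. Hence $\operatorname{diam}Q_n\to0$.

**Step 2** ($Q$ visits each $P_n$ infinitely often, and visits a member of each $\mathcal N_n$). Let $V_n$ be the piece of depth $n$ containing $c_2$. Fix $N$ with $V_N\Subset V_0$.

Given $n$, let $e$ be the first time that $Q$ visits a piece $Z\in\mathcal N_n$. By minimality, the pieces $F^j(Q_{n+e})$ with $j<e$ are pairwise disjoint. So $F^e:Q_{n+e}\to Z$ has degree at most two. All images of $Z$ have closures meeting $\Gamma_0$, so they can contain $c_2$ only at depths less than $N$. Thus $F^{n+e}$ has degree at most $2^{N+1}$ on $Q_{n+e}$.

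Let $r\ge n+e$ be the first time, from $n+e$ on, at which $Q$ visits $V_N$. For $n+e\le j<r$, the piece $F^j(Q_r)$ can contain $c_2$ only if $r-j<N$. So $F^r:Q_r\to V_0$ has degree at most $2^{2N+1}$, and it maps $Q_{r+N}$ onto $V_N$. Now let $n\to\infty$ and apply Lemma 2.3(a).

**Step 3** ($Q$ visits no member of some $\mathcal N_k$). Consider the pieces $Z\notin\mathcal N_k$ of depth $k$. In each piece $S$ of depth $0$, choose a Jordan domain $S'\Subset S$ containing all the sets $\overline Z$ and all the critical values of $F^k$ that lie in $S$. When $F^k(Z)=S$, put $Z'=Z\cap F^{-k}(S')$.

Then $F^k:\bigcup Z'\to\bigcup S'$ is a complex box mapping. It has finitely many domains, which have disjoint closures and are compactly contained in the range. The fiber of $Q$ is a continuum in its non-escaping set.

By [DS22, Theorem C], such a continuum is a point unless it is eventually mapped to meet the connected filled Julia set of a polynomial-like restriction of an iterate. That filled Julia set would avoid every $\Gamma_n$, and so lie in a periodic nest. Its cycle would contain $c_2$, so $(P_n)$ would be periodic. This is excluded in Case 3. ∎

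**Lemma 5.2.** *In Case 4, a nest $Q$ that is never mapped to $(P_n)$ has a one-point fiber.*

*Proof.* Let $\mathcal K=\bigcup_{i<p}F^i(K_a)$. Then $\mathcal P(F)\subset\partial\Delta_a\cup\mathcal K$ and $\mathcal K\cap\overline{\Delta_a}=\emptyset$, so Lemma 2.3(b) is available.

In the primitive case, $\mathcal K$ misses every $\Gamma_n$. Choose $k\ge m$ so that its $p$ components lie in distinct pieces of depth $k-1$. A nest that visits only the depth $k$ pieces meeting $\mathcal K$ follows them cyclically, and so is mapped to $(P_n)$. Hence $Q$ visits infinitely often a piece whose closure misses $\mathcal K$. Lemma 2.3(b) finishes this case.

In the satellite case, call the $q-1$ pieces of depth $1$ that are not adjacent to $\alpha$ *lateral*. Their closures meet $\mathcal K$ only at $\iota\alpha$. The nest $Q$ visits lateral pieces at infinitely many times $n_1<n_2<\cdots$.

A *decoration of level $l$* is a piece that first enters a lateral piece at time $l$, and is mapped onto it at that time. This map is univalent. So the closure of a decoration does not contain $\alpha$, and its set of angles is one arc of length at most $2^{-l}$.

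Within $q$ iterates, a decoration of large level is mapped into $P_n$ with $n$ large. By (3.1) and (4.1), the diameters of decorations therefore tend to zero as the level grows.

Let $K^0=F^{-1}(K_a)$, the $\iota$-invariant small Julia set containing $c_2$. Choose small linearization disks $B\Subset B'=F^q(B)\Subset B''$ at $\alpha$, with $K^0\not\subset B''$ and $\iota B''\cap\mathcal P(F)\subset K^0$. Only finitely many decorations have diameter above a given bound. So there is $\delta>0$ such that every decoration not contained in $B$ misses $\mathbb D(\alpha,\delta)$.

Let $X_i=F^{n_i}(Q_{n_{i+1}+1})$. It lies in a lateral piece. The piece $\iota X_i$ is a decoration lying in a depth $0$ piece $S$ that does not contain $c_2$.

Suppose $\iota X_i\not\subset B$ for infinitely many $i$. Then infinitely many $X_i$ lie in one Jordan subdomain of a lateral piece whose closure misses $\iota\alpha$. Lemma 2.3(b) applies to this subdomain.

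Otherwise, let $h$ be the local inverse of $F^q$ at $\alpha$. For large $i$ we have $\iota X_i=h^{l_i}(X_i')$, where $l_i\ge1$ and $X_i'\subset B'\cap S$ is a decoration not contained in $B$. So $X_i'$ lies in

$$\big(\overline{B'}\cap\overline S\big)\setminus\mathbb D(\alpha,\delta),$$

a compact subset of $B''\setminus K^0$.

The components of $B''\setminus K^0$ are simply connected, and $\iota\circ h^{l_i}$ maps them into the complement of $\mathcal P(F)$. Hence the inverse branch from $X_i'$ to $Q_{n_{i+1}+1}$ extends univalently to the component containing $X_i'$. Only finitely many components occur, and the $X_i'$ stay in fixed compact subsets of them. Lemma 2.3(a) finishes the proof. ∎

**Proposition 5.3.** *Limbs shrink in all four cases.*

*Proof.* In Case 1, $\mathcal P(F)$ lies in some $\Gamma_m$, so the pieces shrink by Lemma 2.3(c). In Case 3, they shrink by Lemma 5.1 and König's lemma. In both cases Lemma 2.5 applies.

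*Case 4.* Take limbs $L_k$ whose wakes converge to an angle $t$. The connected sets $X_k=\phi(L_k\cap T_\infty\cap J(f))$ have the same diameters as the sets $\phi(L_k\cap T_\infty)$. At most two nests have $t$ in all their sets of angles. By (3.1), the $X_k$ accumulate only on the fibers of these nests.

Each such fiber is a point, or is mapped onto $K_a$ by some $F^j$. In the second situation, (4.1) shows that $F^j$ sends every accumulation point in the fiber to $\psi(\eta_g(2^jt))$. So there are only finitely many accumulation points, and $\operatorname{diam}X_k\to0$.

*Case 2.* Let $y_0=\eta(t_0)$, let $m$ be minimal with $y_0\in T_m$, and let $\pm y$ be the preimages of $y_0$. By Lemma 2.2, $\phi^{-1}(c_2)=\{\pm y\}$ and $\phi$ is injective on $T_m$.

The disk $D=\widehat{\mathbb C}\setminus\phi(T_m)$ misses $\mathcal P(F)$. The images of the two inverse branches $h_0,h_1:D\to D$ are separated by the Jordan curve

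$$\Sigma=F^{-1}\big(\phi([v_f,y_0])\big)=\phi([-y,y]).$$

We claim that if $U$ has depth greater than $m+1$, then all drops of $L(U)$ are mapped to the same side of $\Sigma$.

Let $\sigma$ be the arc joining the centers of two of these drops. It misses $[-y,y]$, so $c_2\notin\phi(\sigma)$. Close the arc $\phi_{a_k}([-y,y])$ by a short segment near $c_2$. The resulting loops converge uniformly to $\Sigma$. For large $k$ they miss $\phi_{a_k}(\sigma)$, because $\phi_{a_k}$ is injective. So their winding number relative to the two ends of $\phi_{a_k}(\sigma)$ is zero. The ends of $\phi(\sigma)$ are off $\Sigma$, and the claim follows in the limit.

Now let $U$ have depth greater than $m+n$. Applying the claim to its first $n$ images, all drops of $L(U)$ are mapped into a single set $h_{\varepsilon_0}\circ\dots\circ h_{\varepsilon_{n-1}}(D)$. These sets shrink by Lemma 2.3(c). ∎

### 5.2. The semiconjugacies

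By Proposition 5.3, $\phi$ extends to a continuous semiconjugacy $\phi_f$ on $K(f)$, and $\gamma=\phi_f\circ\eta$ satisfies (2.3). In all four cases, $\gamma$ is constant on the angles of each vertex of $g$. In Case 2 this follows from uniform convergence on each $G_n$.

**Lemma 5.4.** *There is a continuous semiconjugacy $\phi_g:K(g)\to\widehat{\mathbb C}$ with $\phi_g\circ\eta_g=\gamma$ and $\phi_g(v_g)=v_2$. It is injective on each fiber. It maps the interior of $K(g)$ conformally into the Fatou set, away from the preimages of $\Delta_a$.*

*Proof.* In Cases 1–3 we have $K(g)=J(g)$. A point that is not a vertex has finitely many angles, and they form the set $\bigcap I(Y'_n)$, where $(Y_n')$ is its nest. Two consecutive ones are limits of the two ends of complementary arcs of $I(Y'_n)$. So $\gamma$ takes the same value on them. Hence $\gamma$ factors continuously through $\eta_g$. The equality $\phi_g(v_g)=v_2$ follows from Proposition 4.1 and, in Case 3, Lemma 5.1.

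In Case 4 we define $\phi_g$ on each fiber, with values in the corresponding fiber of $F$. On $K_*$ it is $\psi$, and the dynamics transports $\psi$ around the cycle of $K_*$. Every other fiber that is not a point is mapped homeomorphically onto a member of this cycle at its first entry, for both $g$ and $F$. There we lift $\psi$. The remaining fibers are points on both sides, by Lemma 5.2.

By (3.1) and (4.1), $\phi_g(\eta_g(t))=\gamma(t)$ on every fiber whose pieces all have $t$ among their angles. Different fibers meet only at vertices, so $\phi_g$ is well defined, and it is continuous on $J(g)$. It is continuous on the closure of each bounded Fatou component and conformal inside. These components form a null sequence, so the maximum principle gives continuity on $K(g)$. The remaining assertions hold by construction. ∎

**Lemma 5.5.** *If $\gamma(s)=\gamma(t)$, then $\eta(s)$ and $\eta(t)$ are ray equivalent.*

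*Proof.* Put $x=\gamma(s)$, and write $s\sim t$ for the conclusion.

**Step 1** (Separation). Let $u\ne u'$ be angles of one vertex of $g$, and suppose $s$ and $t$ lie in different components of $\mathbb T\setminus\{u,u'\}$. We claim that either $x=\gamma(u)$ or $x$ is an iterated preimage of $c_1$.

Let $\ell=[\eta(u),\eta(u')]$. For a parameter realizing a sufficiently large depth, the image of $\ell$ is a Jordan curve. It separates the images of the drops with wakes near $s$ from those with wakes near $t$. So the loop $\phi_f(\ell)$ separates these drops as well. In Case 2 this follows by passing to the limit in relative winding numbers.

Both families of drops accumulate at $x$, so $x\in\phi_f(\ell)\cap J(F)$. The arc $\ell$ meets $J(f)$ only in roots and in its two ends, which proves the claim.

**Step 2** (Two basic cases). Suppose the orbit of $x$ avoids $c_1$ and $\alpha$. By Step 1, no vertex separates $s$ from $t$, so $\eta_g(s)$ and $\eta_g(t)$ lie in one fiber. By Lemma 5.4 they are equal.

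Suppose $x=\alpha$. We show that $t\in\Theta$. By (3.3) we may assume $t\notin\Theta_\infty$. Let $s'$ be an end of the component of $\mathbb T\setminus\Theta$ containing $t$. By Step 1 and (3.3), no two angles of a vertex strictly separate $s'$ from $t$. So $\eta_g(t)$ lies in a fiber containing $\alpha_g$. By Lemma 5.4 it equals $\alpha_g$, a contradiction.

**Step 3** (Pulling back). Every $x\in J(F)$ has a forward iterate covered by Step 2. By induction we may therefore assume that the lemma holds over $F(x)$.

Lifting a finite ray connection from $2s$ to $2t$ gives $s\sim t$ or $s\sim t+\frac12$. In the second case $x=\iota x$, so $F(x)$ is $v_1=\phi_f(v_f)$ or $v_2=\phi_g(v_g)$. By the inductive assumption, $2t\sim u$ for an angle $u$ of $v_f$ or $v_g$. The two halves of $u$ land together at a critical point. Hence $t\sim t+\frac12$, and so $s\sim t$. ∎

*Proof of Theorem A.* If $g$ has a parabolic fixed point, the result is [FY23, Theorem A].

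If $g$ has an attracting fixed point, the result is classical. Take $F_a$ with a fixed point of the same multiplier. It is conformally conjugate to $g$ on the attracting basin, and hybrid equivalent to $f$ around the complement of the basin. By Carathéodory's theorem these two conjugacies give the mating.

Suppose both fixed points of $g$ are repelling. The maps $\phi_f$ and $\phi_g$ above are continuous semiconjugacies. They embed the two interiors conformally onto disjoint subsets of the Fatou set. On the Julia sets they identify exactly the ray equivalent points, by Lemmas 5.4 and 5.5.

The image of $\phi_f$ contains $J(F)$ and all preimages of $\Delta_a$. In Case 2 both critical orbits end on $\partial\Delta_a$, so there are no other Fatou components. In the other cases, every remaining point lies in a fiber of $F$, and so in the image of $\phi_g$. Hence the two images cover the sphere, and $F$ is a conformal mating of $f$ and $g$. ∎
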